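\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\vol}{vol}

\title[Coarse centerpoint theorem]{A coarse centerpoint theorem with
application to solvable subgroups of automatic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

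\begin{abstract}
We prove a centerpoint theorem for groups of finite coarse dimension. It
implies that in an automatic, semihyperbolic or coarsely convex group of
coarse dimension at most $n$, an elementary amenable subgroup has at most
$Cr^n$ elements of length at most $r$. Thus finitely generated solvable
subgroups are virtually nilpotent, and $BS(p,q)$ is not a subgroup when
$\abs{p}\neq\abs{q}$. Together with a theorem of Kropholler, this shows,
with no hypothesis on the dimension, that every solvable automatic group
is virtually abelian.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated group with a left invariant word metric
$d$. We write $\ell(g):=d(1,g)$, and $B_r$ for the closed ball of radius
$r$ about $1$. We say that $G$ is \emph{combable} if there are an integer
$K\geq 1$ and maps $\gamma_g\colon\{0,1,2,\dots\}\to G$, one for each
$g\in G$, with the following properties for all $g,h$ and $t$.
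\begin{enumerate}[(i)]
 \item $\gamma_g(0)=1$, and $\gamma_g(t)=g$ if $t\geq K\ell(g)+K$.
 \item $d(\gamma_g(t),\gamma_g(t+1))\leq K$.
 \item $d(\gamma_g(t),\gamma_h(t))\leq Kd(g,h)$.
\end{enumerate}
Note that a linear bound on the length of the paths is part of our
definition. This is a very weak form of non-positive curvature. It holds
for automatic groups~\cite{ECHLPT}, and for groups which are
semihyperbolic as metric spaces~\cite{AB}. By Fukaya and
Oguni~\cite[Proposition 7.3]{FO}, the latter include all groups acting
geometrically on coarsely convex spaces.

A basic algebraic consequence of non-positive curvature is that solvable
subgroups are small. Gersten--Short~\cite{GS} and Alonso--Bridson~\cite{AB}
showed that in a group with an \emph{invariant} bounded quasi-geodesic
bicombing, polycyclic subgroups are virtually abelian. Such a group
contains no Baumslag--Solitar group
$BS(p,q)=\langle a,t\mid ta^pt^{-1}=a^q\rangle$ with $\abs{p}\neq\abs{q}$.
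The proofs go through centralizers and need the invariance. For this
reason the statement on polycyclic subgroups in~\cite[Corollary 1.7]{FO}
assumes that the group preserves the system of good quasi-geodesics. For
the same reason, two questions from the beginning of the theory of
automatic groups have, to our knowledge, remained open; see
\cite{GerProb} and \cite{Rees}. Can an automatic group contain $BS(1,2)$?
Is every solvable automatic group virtually abelian? The second question
is attributed to Thurston.

We replace invariance by finiteness of dimension. The \emph{coarse
dimension}, defined in Section~\ref{sec:coarse}, is a quasi-isometry
invariant. It is at most the asymptotic dimension, and at most the
cohomological dimension over any non-zero commutative ring. We know of no
combable group for which it is infinite. Throughout, $n$ is a positive
integer. Our main result on subgroups is the following.

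\begin{theorem}\label{thm:subgroups}
Let $G$ be a combable group of coarse dimension at most $n$. There is a
constant $C$ such that each subgroup $H$ of $G$ satisfies exactly one of
the following.
\begin{enumerate}[\upshape(a)]
 \item $\abs{H\cap B_r}\leq Cr^n$ for all $r\geq 1$.
 \item There is a finite set $S\subset H$ with
       $\abs{S^j}\geq e^{j/\log j}$ for all large $j$.
\end{enumerate}
Every elementary amenable subgroup satisfies {\upshape(a)}. If $G$ has
finite Assouad--Nagata dimension, then so does every amenable subgroup.
\end{theorem}

The ball in (a) is taken in $G$, so (a) restricts the distortion of $H$ as
well as its growth. The group $\Z^n$ shows that the exponent $n$ is
optimal.

\begin{corollary}\label{cor:list}
Let $G$ be a combable group of coarse dimension at most $n$.
\begin{enumerate}[\upshape(1)]
 \item Every finitely generated solvable subgroup of $G$ is virtually
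       nilpotent, with degree of growth at most $n$.
 \item If $a\in G$ has infinite order and $a^p$ is conjugate to $a^q$,
       then $\abs{p}=\abs{q}$. In particular, $G$ does not contain
       $BS(p,q)$ with $\abs{p}\neq\abs{q}$.
 \item Let $\Gamma$ be a non-uniform lattice in a connected simple Lie
       group with finite center and real rank at least $2$. Then every
       homomorphism $\Gamma\to G$ has finite image.
\end{enumerate}
\end{corollary}

So the answer to the first question is negative for all automatic groups
of finite cohomological dimension or finite asymptotic dimension. The
hypotheses are invariant under quasi-isometry. Hence they also hold for
every group which is quasi-isometric to a systolic group, or to a group
acting geometrically on a CAT(0) polyhedral complex.

For the second question we need no hypothesis on the dimension.

\begin{theorem}\label{thm:thurston}
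Every elementary amenable combable group is virtually abelian. In
particular, every solvable automatic group is virtually abelian.
\end{theorem}

The closest earlier results that we know are the following.
\begin{enumerate}
 \item Nilpotent automatic groups are virtually abelian~\cite{ECHLPT}.
       Harkins~\cite{Harkins} extended this to polycyclic groups. Further
       solvable groups were treated by Groves and Hermiller~\cite{GH}.
 \item Gersten~\cite{GerDehn} excluded subgroups $BS(p,q)$ with
       $\abs{p}\neq\abs{q}$ from automatic groups with a finite
       two-dimensional classifying space.
 \item Kropholler~\cite{Kro} bounded the orders of finite subgroups in
       groups of type $FP_\infty$ and finite rational cohomological
       dimension. Theorem~\ref{thm:product} below can be viewed as a
       quantitative analogue for approximate subgroups.
\end{enumerate}

We use the combing only to bound volumes of fillings. Therefore the
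argument also gives lower bounds for the homological filling functions
$FV_k$, whose definition is recalled in Section~\ref{sec:fillings}.

\begin{theorem}\label{thm:dehn}
Let $G$ be a group of type $F_{n+1}$ and of coarse dimension at most $n$.
Suppose that $FV_2,\dots,FV_n$ are bounded by polynomials. Then the
conclusions of Theorem~\ref{thm:subgroups} and Corollary~\ref{cor:list}
hold, with the exponent $n$ replaced by some integer $e$.
\end{theorem}

Thus in finite dimension, a single solvable subgroup of exponential growth
forces some filling function of the ambient group to be superpolynomial.
Higher dimensional fillings are needed here. Indeed $SL_m(\Z)$ with
$m\geq5$ has such subgroups, although its Dehn function is
quadratic~\cite{Young}.

These results come from a coarse form of the following fact about
$\R^n$~\cite{BF,Bar}. For each finite set $F\subset\R^n$, some point lies
in a fixed positive proportion of the simplices with vertices in $F$.
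Gromov~\cite{Gro10} proved that this remains true for arbitrary continuous
simplices. We observe that his argument applies to simplices in a group of
finite coarse dimension (Theorem~\ref{thm:center}). In a combable group we
can fill simplices equivariantly, using $O(r^n)$ points when the diameter
is $r$. Now suppose that $F$ is almost invariant under a finite set $A$.
Then all $A$-translates of a centerpoint of $F$ are again centerpoints. So
some simplex passes near a fixed proportion of them, and this bounds the
size of $A$. More precisely, we have the following.

\begin{theorem}\label{thm:product}
Let $G$ be a combable group of coarse dimension at most $n$. There is a
constant $C$ such that for all non-empty finite sets $A,F\subset G$ and
all $r\geq\max\{1,\diam F\}$, we have
\[
 \abs{A}\leq Cr^n\left(\frac{\abs{AF}}{\abs{F}}\right)^{n+1}.
\]
\end{theorem}

\begin{remark}
We do not know how to remove the hypothesis on the dimension from
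Theorem~\ref{thm:subgroups}. So the first question is not settled for
automatic groups of infinite coarse dimension, if there are any. We also
do not know whether ``nilpotent'' can be replaced by ``abelian'' in
Corollary~\ref{cor:list}~(1) when $n\geq4$.
\end{remark}

The paper is organized as follows. In Section~\ref{sec:coarse}, we define
the coarse dimension. In Section~\ref{sec:fillings}, we construct
equivariant fillings of simplices. In Section~\ref{sec:main}, we prove the
centerpoint theorem and Theorem~\ref{thm:product}. In
Section~\ref{sec:subgroups}, we prove Theorem~\ref{thm:subgroups},
Corollary~\ref{cor:list} and Theorem~\ref{thm:dehn}. In
Section~\ref{sec:solvable}, we prove Theorem~\ref{thm:thurston}.

\section{Coarse geometry}\label{sec:coarse}

From now on, $G$ is a finitely generated group and $R$ is a commutative
ring with $1\neq0$.

\subsection{Chains}
Let $C_k(G)$ be the free $R$-module with basis $G^{k+1}$. We call the
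basis elements $\sigma=(x_0,\dots,x_k)$ \emph{simplices} of dimension $k$.
Repeated vertices are allowed. The boundary is
\[
 \partial(x_0,\dots,x_k):=\sum_{i=0}^k(-1)^i
 (x_0,\dots,\widehat{x_i},\dots,x_k),
\]
and the augmentation $\varepsilon\colon C_0(G)\to R$ is the sum of the
coefficients. By a \emph{$0$-cycle} we mean an element of
$\ker\varepsilon$. All chain maps are required to preserve the
augmentation. With the diagonal left action, $C_*(G)$ is a free resolution
of $R$ over $RG$. Every map $f\colon G\to G'$ induces a chain map $f_*$.

For $s\geq0$, let $C_*^s(G)$ be the subcomplex spanned by the simplices of
diameter at most $s$. For a chain $z$, we denote by $\vol(z)$ the number of
simplices which have a non-zero coefficient in $z$. We denote by
$[z]\subset G$ the set of all vertices of these simplices.

\subsection{Coarse dimension}
The following is a variant of the coarse cohomological dimension studied
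by Margolis~\cite{Mar}.

\begin{definition}\label{def:dim}
We write $\dim_RG\leq n$ if for each $s\geq0$ there exist $L\geq0$ and a
chain map $\pi\colon C_*^s(G)\to C_*(G)$ such that
\begin{enumerate}
 \item $\pi=0$ in all degrees greater than $n$, and
 \item $[\pi(x_0,\dots,x_k)]\subset x_0B_L$ for each simplex
       $(x_0,\dots,x_k)$ of diameter at most $s$.
\end{enumerate}
We say that $G$ has \emph{coarse dimension at most $n$} if
$\dim_RG\leq n$ for some $R$.
\end{definition}

\begin{lemma}\label{lem:dim}
Each of the following implies $\dim_RG\leq n$.
\begin{enumerate}[\upshape(1)]
 \item $\cd_RG\leq n$.
 \item $\asdim G\leq n$.
 \item $G$ is quasi-isometric to a group $G'$ with $\dim_RG'\leq n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We fix $s\geq 0$.

(1) Let $P_*$ be a projective resolution of $R$ over $RG$ of length at
most $n$. There are equivariant chain maps $C_*(G)\to P_*\to C_*(G)$. Let
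$\pi$ be the restriction of their composite. It vanishes in degrees
greater than $n$. There are only finitely many orbits of simplices of
dimension at most $n$ and diameter at most $s$. So a constant $L$ exists.

(2) There is a uniformly bounded cover $\mathcal U$ of $G$ of multiplicity
at most $n+1$ such that each ball $xB_s$ lies in some member $U(x)$. We
choose a point $p(U)\in U$ for each $U\in\mathcal U$, and set
$q(x):=p(U(x))$. Then $d(x,q(x))$ is bounded. If $(x_0,\dots,x_k)$ has
diameter at most $s$, then all $U(x_i)$ contain $x_0$. Hence at most $n+1$
of the points $q(x_i)$ are distinct.

We fix a total order on $G$. Let $\theta$ send each simplex with a
repeated vertex to $0$, and each other simplex to its increasing
rearrangement, multiplied by the sign of the permutation. This is the
usual chain map through the complex of oriented chains. Then
$\pi:=\theta\circ q_*$ has the required properties.

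(3) Let $f\colon G\to G'$ be a quasi-isometry with a quasi-inverse $g$.
Then $f_*$ maps $C_*^s(G)$ into $C_*^{s'}(G')$ for some $s'$. We take a
map $\pi'$ for $G'$ and $s'$, and set $\pi:=g_*\circ\pi'\circ f_*$.
\end{proof}

If $G$ acts on a contractible $n$-dimensional simplicial complex with
finite stabilizers, then the rational chains of the complex form a
projective resolution, so $\cd_\Q G\leq n$. In particular, systolic groups
and groups acting geometrically on CAT(0) polyhedral complexes have finite
coarse dimension.

\section{Equivariant fillings}\label{sec:fillings}

\begin{definition}
An \emph{$n$-filling} of $G$ over $R$ is a $G$-equivariant chain map
\[
 \varphi\colon C_k(G)\to C_k^s(G)\qquad(0\leq k\leq n+1)
\]
for some $s\geq0$, which is the identity in degree $0$. Its \emph{volume
function} is
\[
 V_\varphi(r):=\max\{\vol(\varphi\sigma):\dim\sigma\leq n,\
 \diam\sigma\leq r\}.
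\]
\end{definition}

We do not require that nearby simplices have nearby fillings. This is why
a combing with a fixed base point suffices. The construction is the
standard one by cones; compare \cite[Chapter 10]{ECHLPT} and \cite{Alo}.

\begin{lemma}\label{lem:cone}
Let $G$ be combable with constant $K$, and let $r\geq1$. Let
$z\in C_k^s(G)$ be a cycle with $[z]\subset B_r$. Then there exists
$b\in C_{k+1}^{Ks+K}(G)$ such that
\[
 \partial b=z,\qquad \vol(b)\leq 4K(k+1)r\vol(z),\qquad
 [b]\subset B_{3K^2r}.
\]
\end{lemma}

\begin{proof}
We may assume $z\neq0$. Set $f_t(g):=\gamma_g(t)$ and
$T:=\lceil Kr+K\rceil\leq 3Kr$. Then $f_0$ is constant and $f_T$ is the
identity on $B_r$. The prism operator
\[
 P_t(x_0,\dots,x_k):=\sum_{i=0}^k(-1)^i
 (f_tx_0,\dots,f_tx_i,f_{t+1}x_i,\dots,f_{t+1}x_k)
\]
satisfies $\partial P_tz=(f_{t+1})_*z-(f_t)_*z$. By (ii) and (iii), the
simplices of $P_tz$ have diameter at most $Ks+K$. The cycle $(f_0)_*z$
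lies in the acyclic complex $C_*(\{1\})$, so it is the boundary of a
multiple $b_0$ of the simplex $(1,\dots,1)$. Set
$b:=b_0+\sum_{t=0}^{T-1}P_tz$. Then $\partial b=z$,
$\vol(b)\leq 1+(k+1)T\vol(z)$ and $[b]\subset B_{KT}$.
\end{proof}

\begin{proposition}\label{prop:comb}
A combable group has an $n$-filling $\varphi$ over $R$ such that, for some
constant $C$, we have $V_\varphi(r)\leq Cr^n$ for all $r\geq1$.
\end{proposition}

\begin{proof}
By induction on $k$, we construct $\varphi\colon C_k(G)\to C_k^{s_k}(G)$
and a constant $M_k$ with the following property. For $r\geq1$ and for
$\sigma=(x_0,\dots,x_k)$ with $\diam\sigma\leq r$,
\[
 \vol(\varphi\sigma)\leq M_kr^k,\qquad
 [\varphi\sigma]\subset x_0B_{M_kr}.
\]
For $k=0$ we take the identity. Suppose that $\varphi$ is defined up to
degree $k$. Let $\sigma=(1,x_1,\dots,x_{k+1})$ and
$r:=\max\{1,\diam\sigma\}$. Then $z:=\varphi\partial\sigma$ is a cycle
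with $\vol(z)\leq(k+2)M_kr^k$ and $[z]\subset B_{(M_k+1)r}$. We define
$\varphi\sigma$ to be the chain given by Lemma~\ref{lem:cone}, and we
extend $\varphi$ equivariantly. The required bounds follow from that
lemma.
\end{proof}

Now let $G$ be of type $F_{n+1}$. Let $X$ be the universal cover of a
$K(G,1)$ with one vertex and finite $(n+1)$-skeleton. We equip the
integral cellular chains of $X$ with the $\ell^1$-norm. For
$2\leq k\leq n$, let $FV_k(l)$ be the least number such that each
$(k-1)$-cycle of norm at most $l$ bounds a $k$-chain of norm at most
$FV_k(l)$.

\begin{proposition}\label{prop:poly}
If $FV_2,\dots,FV_n$ are bounded by polynomials, then $G$ has an
$n$-filling over $R$ whose volume function is bounded by a polynomial.
\end{proposition}

\begin{proof}
It is enough to treat $R=\Z$ and then tensor with $R$. We identify the
vertex set of $X$ with $G$. We define an equivariant chain map
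$\alpha\colon C_*(G)\to C_*(X)$ inductively on orbit representatives. It
is the identity on vertices, and it sends a $1$-simplex to a shortest edge
path. For $\dim\sigma\geq2$, we let $\alpha\sigma$ be a chain of least
norm with boundary $\alpha\partial\sigma$. If $\dim\sigma\leq n$, then the
norm of $\alpha\sigma$ is bounded by a polynomial in $\diam\sigma$.

Let $\beta\colon C_*(X)\to C_*(G)$ be an equivariant chain map which is
the identity on vertices. There are finitely many orbits of cells of
dimension at most $n+1$. So the images of these cells have bounded volume
and lie in $C_*^s(G)$ for some $s$. We set $\varphi:=\beta\circ\alpha$.
\end{proof}

\section{Main result}\label{sec:main}

\subsection{Setting}
In this section we suppose that $\dim_RG\leq n$, and we fix an $n$-filling
$\varphi$ of $G$ over $R$. For $\sigma=(x_0,\dots,x_n)\in G^{n+1}$, we
define the \emph{filled simplex}
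\[
 \Delta(\sigma):=\bigcup_{k=0}^n[\varphi(x_0,\dots,x_k)]\subset G.
\]
For all $g\in G$, we have
\begin{equation}\label{eq:delta}
 \Delta(g\sigma)=g\Delta(\sigma),\qquad
 \abs{\Delta(\sigma)}\leq(n+1)^2V_\varphi(\diam\sigma).
\end{equation}

\begin{theorem}[Coarse centerpoint theorem]\label{thm:center}
There exist $c>0$ and $L\geq0$ with the following property. For every
non-empty finite set $F\subset G$, there is a point $w\in G$ such that
\[
 \abs{\{\sigma\in F^{n+1}:d(w,\Delta(\sigma))\leq L\}}\geq c\abs{F}^{n+1}.
\]
\end{theorem}

The proof follows Gromov's proof of his overlap theorem~\cite{Gro10}, in
the cochain form of Dotterrer--Kaufman--Wagner~\cite{DKW}. There the
target is a manifold. Here we use only that the target has no chains in
degree $n+1$, and that each simplex is a face of boundedly many simplices.

\subsection{Cochains on a finite set}
Let $F$ be a non-empty finite set. A \emph{$k$-cochain} is a map
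$u\colon F^{k+1}\to R$. We extend it linearly to chains and set
$\delta u:=u\circ\partial$. The \emph{density} of $u$ is
\[
 \norm{u}:=\frac{\abs{\{\sigma\in F^{k+1}:u(\sigma)\neq0\}}}{\abs{F}^{k+1}}.
\]
It is subadditive, and it does not increase under multiplication by an
element of $R$. The next lemma is the well known coboundary expansion of
the full simplex~\cite{MW,Gro10}.

\begin{lemma}\label{lem:expansion}
Let $z$ be a $k$-cochain with $\delta z=0$.
\begin{enumerate}[\upshape(1)]
 \item If $k\geq1$, then $z=\delta h$ for a $(k-1)$-cochain $h$ with
       $\norm{h}\leq\norm{z}$.
 \item If $k=0$ and $\norm{z}<1$, then $z=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in F$, set $h_y(x_1,\dots,x_k):=z(y,x_1,\dots,x_k)$. The equation
$\delta z(y,x_0,\dots,x_k)=0$ says that $\delta h_y=z$. The average of
$\norm{h_y}$ over $y\in F$ equals $\norm{z}$. This proves (1). A
$0$-cochain with $\delta z=0$ is constant, which proves (2).
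\end{proof}

\subsection{Proof of the centerpoint theorem}
Let $s$ be such that $\varphi$ takes values in $C_*^s(G)$. We take $\pi$
and $L$ for this $s$ as in Definition~\ref{def:dim}. Then
\[
 \psi:=\pi\circ\varphi\colon C_k(G)\to C_k^{2L}(G)\qquad(0\leq k\leq n+1)
\]
is a chain map which vanishes in degree $n+1$. Set
\[
 D:=(n+2)\abs{B_{2L}},\qquad c:=(1+D)^{-n}.
\]

In this proof, $\tau,\eta,\zeta$ denote simplices of diameter at most $2L$
and dimension at most $n+1$. Let $[\eta:\tau]\in R$ be the coefficient of
$\tau$ in $\partial\eta$. If it is non-zero, then $\eta$ is obtained from
$\tau$ by inserting one vertex, which lies within distance $2L$ of the
first vertex of $\tau$. So for each $\tau$ there are at most $D$ such
$\eta$. In the sums below, $\eta$ has dimension $\dim\tau+1$ and $\zeta$
has dimension $\dim\tau+2$.

Let $F\subset G$ be non-empty and finite. For $\tau$ of dimension $k$, we
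define a $k$-cochain $u_\tau$ on $F$ by letting $u_\tau(\sigma)$ be the
coefficient of $\tau$ in $\psi\sigma$. Only finitely many $u_\tau$ are
non-zero, and $u_\tau=0$ if $\dim\tau=n+1$. Since $\psi$ is a chain map,
\begin{equation}\label{eq:chain}
 \delta u_\tau=\sum_\eta[\eta:\tau]u_\eta\quad(\dim\tau\leq n),
 \qquad\qquad\sum_{\dim\tau=0}u_\tau=1.
\end{equation}

We claim that $\norm{u_\tau}\geq c$ for some $\tau$. Suppose not. By
downward induction on $k=\dim\tau$, we construct $k$-cochains $z_\tau$
with
\begin{equation}\label{eq:ind}
 \delta z_\tau=0,\qquad\norm{z_\tau}<(1+D)^{-k},
\end{equation}
and, when $k\geq1$, cochains $h_\tau$ with $\delta h_\tau=z_\tau$ and
$\norm{h_\tau}\leq\norm{z_\tau}$. By Lemma~\ref{lem:expansion}~(1), it is
enough to construct $z_\tau$.

For $k=n$ we set $z_\tau:=u_\tau$. Then \eqref{eq:ind} follows from
\eqref{eq:chain} and the choice of $c$. For $k<n$ we set
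\begin{equation}\label{eq:z}
 z_\tau:=u_\tau-\sum_\eta[\eta:\tau]h_\eta.
\end{equation}
With the convention that $h_\zeta=0$ for $\dim\zeta=n+1$, this formula
also holds for $k=n$. By \eqref{eq:chain} and $\partial\partial=0$, we
have
\[
 \delta z_\tau=\sum_\eta[\eta:\tau](u_\eta-z_\eta)
 =\sum_\zeta\sum_\eta[\zeta:\eta][\eta:\tau]h_\zeta=0.
\]
Moreover,
\[
 \norm{z_\tau}<c+D(1+D)^{-k-1}\leq(1+D)^{-k}.
\]
This completes the induction. We remark that $h_\tau=0$ whenever
$z_\tau=0$. Hence only finitely many of these cochains are non-zero.

For $\dim\tau=0$, Lemma~\ref{lem:expansion}~(2) and \eqref{eq:ind} give
$z_\tau=0$. So by \eqref{eq:chain} and \eqref{eq:z},
\[
 1=\sum_{\dim\tau=0}u_\tau
  =\sum_{\dim\eta=1}\varepsilon(\partial\eta)h_\eta=0.
\]
This contradiction proves the claim.

Now we take $\tau$ with $\norm{u_\tau}\geq c$. Then $k:=\dim\tau\leq n$.
Let $w$ be a vertex of $\tau$. If $u_\tau(x_0,\dots,x_k)\neq0$, then
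$w\in[\pi\rho]$ for some simplex $\rho$ of the chain
$\varphi(x_0,\dots,x_k)$. So $w$ is within distance $L$ of the first
vertex of $\rho$. Therefore $d(w,\Delta(x_0,\dots,x_n))\leq L$ for every
choice of $x_{k+1},\dots,x_n\in F$. This gives at least $c\abs{F}^{n+1}$
simplices, and completes the proof of Theorem~\ref{thm:center}. \qed

\subsection{Product sets}

\begin{theorem}\label{thm:general}
There is a constant $C_1$ such that for all non-empty finite sets
$A,F\subset G$,
\[
 \abs{A}\leq C_1V_\varphi(\diam F)
 \left(\frac{\abs{AF}}{\abs{F}}\right)^{n+1}.
\]
\end{theorem}

\begin{proof}
Let $w$ be a point given by Theorem~\ref{thm:center} for $F$. We count the
set
\[
 P:=\{(a,\sigma):a\in A,\ \sigma\in(aF)^{n+1},\
 d(aw,\Delta(\sigma))\leq L\}
\]
in two ways. By \eqref{eq:delta}, each $a\in A$ occurs in at least
$c\abs{F}^{n+1}$ pairs.

On the other hand, each $\sigma$ which occurs lies in $(AF)^{n+1}$ and has
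diameter at most $\diam F$. For such a $\sigma$, the point $aw$ lies in
$\Delta(\sigma)B_L$, and it determines $a$. So by \eqref{eq:delta},
\[
 c\abs{A}\abs{F}^{n+1}\leq\abs{P}\leq
 (n+1)^2\abs{B_L}V_\varphi(\diam F)\abs{AF}^{n+1}.\qedhere
\]
\end{proof}

Theorem~\ref{thm:product} follows from Theorem~\ref{thm:general} and
Proposition~\ref{prop:comb}.

\section{Application to subgroups}\label{sec:subgroups}

In this section, $G$ is as in Theorem~\ref{thm:subgroups} or as in
Theorem~\ref{thm:dehn}. By Theorem~\ref{thm:general} and
Propositions~\ref{prop:comb} and~\ref{prop:poly}, there exist $C_0\geq1$
and an integer $e\geq1$ such that
\begin{equation}\label{eq:main}
 \abs{A}\leq C_0r^e\left(\frac{\abs{AF}}{\abs{F}}\right)^{n+1}
\end{equation}
for all non-empty finite $A,F\subset G$ and $r\geq\max\{1,\diam F\}$. If
$G$ is combable, we take $e=n$. We will use only this inequality. Set
\[
 C_2:=2^{(2n+3)e}C_0.
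\]
We say that a subgroup $H$ is \emph{thin} if
$\abs{H\cap B_r}\leq C_2r^e$ for all $r\geq1$.

\subsection{A gap for the growth}

\begin{proposition}\label{prop:gap}
Let $r\geq1$, and let $S\subset B_r$ satisfy $\abs{S}>C_2r^e$. Then
$\abs{S^j}\geq\exp(j/\log j)$ for all large $j$.
\end{proposition}

\begin{proof}
Set $v(j):=\log\abs{S^j}$ and $b(j):=\log C_0+e\log(2jr)$. Both functions
are non-decreasing. Since $\diam S^j\leq2jr$, the inequality
\eqref{eq:main} for $A=S^i$ and $F=S^j$ gives
\begin{equation}\label{eq:increment}
 v(i+j)-v(j)\geq\frac{v(i)-b(j)}{n+1}\qquad(i,j\geq1).
\end{equation}

First we take $i=j$. The function $u:=v-b$ satisfies
\[
 u(2j)\geq\Bigl(1+\frac1{n+1}\Bigr)u(j)-e\log2.
\]
So $u(j)\geq(2n+2)e\log2$ implies $u(2j)\geq(1+\frac1{2n+2})u(j)$. By the
choice of $C_2$, we have $u(1)\geq(2n+2)e\log 2$. Hence $u(2^m)$ grows
exponentially in $m$. It follows that there is $\alpha>0$ such that
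$v(j)\geq j^\alpha$ for all large $j$.

Next, suppose that $J\geq4i$ and $v(i)\geq2b(J)$. We sum
\eqref{eq:increment} over $j=1,1+i,1+2i,\dots$ as long as $i+j\leq J$.
This gives
\begin{equation}\label{eq:boost}
 v(J)\geq\Bigl\lfloor\frac{J-1}{i}\Bigr\rfloor\frac{v(i)}{2n+2}
 \geq\frac{J}{4n+4}\cdot\frac{v(i)}{i}.
\end{equation}
We note that $b(J)=O(\log J)$. For large $J$, the integer
$i:=\lceil(\log J)^{2/\alpha}\rceil$ satisfies $v(i)\geq(\log J)^2$. So
\eqref{eq:boost} applies, and
\[
 v(J)\geq J/(\log J)^{2/\alpha}\quad\text{for all large }J.
\]
By this estimate, \eqref{eq:boost} also applies to
$i:=\lceil(\log J)^2\rceil$ when $J$ is large. For this $i$ we obtain
\[
 v(J)\geq\frac{J}{(4n+4)(\log i)^{2/\alpha}}\geq\frac{J}{\log J}
\]
for all large $J$.
\end{proof}

\begin{corollary}\label{cor:thin}
Let $H$ be a subgroup of $G$. Suppose that for each finite $S\subset H$,
the function $j\mapsto\abs{S^j}$ is bounded by a polynomial. Then $H$ is
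thin.
\end{corollary}

\begin{proof}
Otherwise Proposition~\ref{prop:gap} applies to $S=H\cap B_r$ for some
$r$.
\end{proof}

\subsection{Elementary amenable subgroups}

\begin{proposition}\label{prop:EA}
Every elementary amenable subgroup of $G$ is thin.
\end{proposition}

\begin{proof}
Every elementary amenable group is obtained from the trivial group by
transfinite iteration of two operations: directed unions, and extensions
whose quotient is finitely generated and virtually
abelian~\cite[Section 3]{KLM}. So it is enough to show that both
operations, performed inside $G$, preserve thinness.

Since balls are finite and $C_2$ is fixed, a directed union of thin
subgroups is thin. Now let $N$ be a thin normal subgroup of $H\leq G$ such
that $H/N$ is virtually abelian. Let $S\subset H\cap B_r$ with $r\geq 1$,
and let $\bar S$ be its image in $H/N$. If $x,y\in S^j$ have the same
image, then $x^{-1}y\in N\cap B_{2jr}$. Thus
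\[
 \abs{S^j}\leq C_2(2jr)^e\abs{\bar S^j}.
\]
The right hand side is bounded by a polynomial in $j$. By
Corollary~\ref{cor:thin}, $H$ is thin.
\end{proof}

\subsection{Amenable subgroups}
The group $G$ has \emph{finite Assouad--Nagata dimension} if there are
constants $m,\Lambda\geq 1$ with the following property. For each
$r\geq1$, $G$ is covered by $m$ families of sets of diameter at most
$\Lambda r$, such that distinct members of the same family are at distance
greater than $r$.

Under this assumption, we can replace the diameter of $F$ in
\eqref{eq:main} by the radius of $A$. The idea of cutting F{\o}lner sets
by such covers appears in the work of Nowak~\cite{Now}.

\begin{proposition}\label{prop:AN}
Suppose that $G$ has finite Assouad--Nagata dimension. Then there is a
constant $C_3$ such that for $r\geq1$ and for all non-empty finite sets
$A\subset B_r$ and $F\subset G$,
\[
 \abs{A}\leq C_3r^e\left(\frac{\abs{AF}}{\abs{F}}\right)^{n+1}.
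\]
In particular, every amenable subgroup of $G$ is thin.
\end{proposition}

\begin{proof}
We take the $m$ families for $2r$. For a member $U$, set
$F_U:=F\cap U^{-1}$. One of the families, say $\mathcal U$, satisfies
$\sum_{U\in\mathcal U}\abs{F_U}\geq\abs{F}/m$.

The sets $AF_U$ with $U\in\mathcal U$ are pairwise disjoint. Indeed, if
$ax^{-1}=a'y^{-1}$ with $a,a'\in A$, then
$d(x,y)=\ell(a^{-1}a')\leq2r$. Hence
$\sum_{U\in\mathcal U}\abs{AF_U}\leq\abs{AF}$. So there is $U$ with
$F_U\neq\emptyset$ and
\[
 \frac{\abs{AF_U}}{\abs{F_U}}\leq m\frac{\abs{AF}}{\abs{F}}.
\]
We choose $x\in U$. Then $F_Ux\subset B_{2\Lambda r}$, and the left hand
side does not change when we replace $F_U$ by $F_Ux$. Now \eqref{eq:main}
for $A$ and $F_Ux$ gives the inequality, with
$C_3:=C_0(4\Lambda)^em^{n+1}$.

Let $H$ be an amenable subgroup, and set $A:=H\cap B_r$. There is a
non-empty finite set $F\subset H$ with $\abs{AF}\leq2\abs{F}$. So
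$\abs{H\cap B_r}\leq2^{n+1}C_3r^e$ for all $r\geq1$. By
Corollary~\ref{cor:thin}, $H$ is thin.
\end{proof}

\subsection{Proofs of the results in the introduction}
We give the proofs with the exponent $e$. Thus they also prove
Theorem~\ref{thm:dehn}.

\begin{proof}[Proof of Theorem~\ref{thm:subgroups}]
Set $C:=C_2$, so that (a) says that $H$ is thin. If (a) holds, then
$\abs{S^j}$ is bounded by a polynomial in $j$ for each finite
$S\subset H$, so (b) fails. If (a) fails, then (b) holds by
Proposition~\ref{prop:gap}. The remaining statements are
Propositions~\ref{prop:EA} and~\ref{prop:AN}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:list}]
(1) A finitely generated thin subgroup has polynomial growth of degree at
most $e$. It is virtually nilpotent by Gromov's theorem~\cite{Gro81}.

For (2) and (3), we first note that
\begin{equation}\label{eq:log}
 \text{if $\ell(a^N)=O(\log N)$ as $N\to\infty$, then $a$ has finite
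 order.}
\end{equation}
Indeed, otherwise $\abs{\langle a\rangle\cap B_r}$ would grow
exponentially in $r$, while $\langle a\rangle$ is thin.

(2) Suppose that $ta^pt^{-1}=a^q$ with $\abs{p}<\abs{q}$. We write an
integer $N$ as $N=qM+k$ with $\abs{k}<\abs{q}$ and
$\abs{M}\leq\abs{N}/\abs{q}$. Then $a^N=ta^{pM}t^{-1}a^k$. So
$\ell(a^N)-\ell(a^{pM})$ is bounded above by a constant, and
$\abs{pM}\leq\abs{p/q}\abs{N}$. By iteration, $\ell(a^N)=O(\log N)$. Hence
$a$ has finite order by \eqref{eq:log}.

(3) By Lubotzky--Mozes--Raghunathan~\cite{LMR}, $\Gamma$ contains an
element $a$ of infinite order such that the word length of $a^N$ in
$\Gamma$ is $O(\log N)$. A homomorphism $f\colon\Gamma\to G$ is Lipschitz,
so $f(a)$ has finite order by \eqref{eq:log}. Thus the kernel of $f$ is
infinite. It has finite index by the normal subgroup theorem of
Margulis~\cite{Margulis}.
\end{proof}

\section{Solvable combable groups}\label{sec:solvable}

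In this section we use that the exponent in Theorem~\ref{thm:subgroups} is
exactly the dimension.

\begin{proof}[Proof of Theorem~\ref{thm:thurston}]
Let $G$ be an infinite elementary amenable combable group. Combable groups
are of type $FP_\infty$~\cite{Alo}, and countable elementary amenable
groups belong to Kropholler's class $\mathbf H\mathfrak F$~\cite{Kro}. A
group of type $FP_\infty$ in this class has finite rational cohomological
dimension~\cite{Kro}. In fact it acts with finite stabilizers on a finite
dimensional contractible complex~\cite{KM}. So $G$ has finite coarse
dimension by Lemma~\ref{lem:dim}.

By Theorem~\ref{thm:subgroups} for $H=G$, the group $G$ has polynomial
growth. Therefore it has a torsion-free nilpotent subgroup $N$ of finite
index~\cite{Gro81}. Let $\rho_i$ be the rank of the $i$-th quotient of the
lower central series of $N$. Then $\cd_\Q G$ is the Hirsch length
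$h:=\sum_i\rho_i\geq1$, and the degree of growth of $G$ is
$\sum_ii\rho_i$~\cite{Bass}.

We apply Theorem~\ref{thm:subgroups} again, now with $n=h$. We obtain
\[
 \sum_ii\rho_i\leq\sum_i\rho_i.
\]
Hence $\rho_i=0$ for all $i\geq2$. So the commutator subgroup of $N$ is
finite, and therefore trivial.
\end{proof}

Finally, we state what we have obtained for coarsely convex spaces. In
contrast to \cite[Corollary 1.7~(4)]{FO}, the action need not preserve any
system of good quasi-geodesics.

\begin{corollary}
Let $G$ be a group acting properly and cocompactly by isometries on a
proper coarsely convex space $X$.
\begin{enumerate}[\upshape(1)]
 \item If $G$ is elementary amenable, then it is virtually abelian.
 \item If $\asdim X\leq n$ or $\cd_\Q G\leq n$, then every finitely
       generated elementary amenable subgroup of $G$ is virtually
       nilpotent, with degree of growth at most $n$. It is virtually
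       abelian if $n\leq3$.
\end{enumerate}
\end{corollary}

\begin{proof}
The group $G$ is finitely generated and quasi-isometric to $X$. The space
$X$ admits a bounded quasi-geodesic bicombing~\cite[Proposition 7.3]{FO},
and this property is invariant under
quasi-isometry~\cite[Theorem 1.1]{AB}. The paths from $1$ in such a
bicombing of $G$ satisfy (i), (ii) and (iii). Thus $G$ is combable.

Now (1) follows from Theorem~\ref{thm:thurston}. The first part of (2)
follows from Lemma~\ref{lem:dim}, Theorem~\ref{thm:subgroups} and
\cite{Gro81}. A finitely generated torsion-free nilpotent group which is
not abelian has $\rho_1\geq2$ and $\rho_2\geq1$. So its degree of growth
is at least $4$.
\end{proof}

\end{document}
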